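# Interacting classical dimers on the square lattice: a nonperturbative proof of criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that close-packed square-lattice dimers with an aligning plaquette interaction are critical at all temperatures $T\ge T_0=1/\ln(5/4)\approx4.48$. In this range there is no crystalline order, the height is delocalized, and the dimer and monomer correlators are bounded above and below by power laws. The monomer correlator decays at least as fast as $r^{-2/(\pi T)}$ at every temperature. For $T\ge T_0$ we also show that the zeros in the monomer fugacity are purely imaginary, and that arbitrarily weak doping makes correlations decay exponentially. The proof absorbs the interaction exactly into a product of determinants, one for each row and column of plaquettes.

---

Dimers with only a hard-core interaction are well understood. At close packing the square-lattice model is solvable [1], and its dimer and monomer correlations are algebraic [2,3]. At positive monomer fugacity the Heilmann–Lieb theorem excludes any phase transition [4]. An attraction between parallel dimers removes both tools, and it produces columnar order at low temperature [5,6]. Alet *et al.* [7] found numerically that this crystal melts at $T_c=0.65(1)$, through a Kosterlitz–Thouless transition, into a critical phase. From a Coulomb gas picture they predicted that monomers destroy that phase.

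The best rigorous results on the critical phase are due to Giuliani, Mastropietro and Toninelli [8] (see also [9]). They obtain Gaussian height fluctuations and the asymptotics of dimer correlations by renormalization. Their theorems require a sufficiently small coupling, with no numerical value, and do not cover monomers. The monomer bounds of [10,11] avoid exact solvability, but do not cover the plaquette interaction.

Here we establish criticality on an explicit temperature range, without expanding in the coupling. We obtain bounds rather than exact exponents. To our knowledge, the results on the monomer correlator and on arbitrarily weak doping were not previously known at any temperature in the critical phase.

*Model* — Let $\Lambda$ be the $L\times L$ torus, with $L\ge4$ even and distances measured in the sup norm. For $S\subset\Lambda$ put

$$Z(S)=\sum_{\omega}e^{\lambda N(\omega)},\qquad \lambda=-v/T,\qquad u=e^\lambda-1. \tag{1}$$

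The sum is over dimer coverings of $\Lambda\setminus S$, and $N(\omega)$ counts plaquettes carrying two parallel dimers. We take $v=-1$ unless stated otherwise.

The close-packed model is $S=\emptyset$, and the monomer correlator is $M_L(x,y)=Z(\{x,y\})/Z(\emptyset)$. We write $\langle\cdot\rangle$ and $M$ for limits along any sequence $L\to\infty$ on which local expectations and $M_L$ converge. Such sequences exist because $M_L\le1$, by Eq. (10) below.

Let $M(n)=M(0,(n,0))$. Let $G(n)$ be the covariance of the occupation numbers of two vertical edges side by side at distance $n$. The height $h$ lives on plaquettes. It changes by $n_e-\frac14$ when an edge $e$, with occupation number $n_e$, is crossed with its even site on the left. Plaquettes are labeled by their lower left corners, and

$$V(n)=\langle[h(n,0)-h(0,0)]^2\rangle .$$

The positive constants $c,C$ may depend on $T$.

*High temperature phase* — Set $\gamma=2/(\pi T)$.

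**Theorem 1.** *Let $T_0\le T<\infty$, that is, $0<u\le\frac14$.*

*(a) If $|F|,|F'|\le1$ depend on the dimers touching finite sets $A,B$ at distance $d\ge1$, then*

$$|\langle FF'\rangle-\langle F\rangle\langle F'\rangle|\le C|A||B|\,d^{-\gamma}.$$

*In particular there is no columnar, plaquette or other long-range order of a local observable.*

*(b) For odd $n\ge1$, with $\kappa=12\lceil4T\rceil$,*

$$c\,n^{-2}\le M(n)\le C\,n^{-\gamma},\qquad c\,n^{-\kappa}\le G(n)\le C\,n^{-\gamma}.$$

*Moreover $\sum_{n\ge1} n|G(n)|=\infty$, so $G(n)$ is not $O(n^{-2-\epsilon})$ for any $\epsilon>0$.*

*(c) $V(n)\to\infty$, and $V(n)\le C\ln n$ for $n\ge2$.*

*The upper bounds on $M$ and $V$ hold for all $0<T<\infty$.*

We first locate the zeros of the partition function, and deduce that the monomer correlator dominates all other correlations. We then show that it decays. Finally, the discreteness of the height prevents this decay from being fast.

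*Determinant representation* — A *ladder* is a closed row or column of $L$ plaquettes. Its *rungs* are the edges separating these plaquettes, and its other edges are *legs*. Each edge of $\Lambda$ is a rung of one ladder and a leg of two.

For each pair of opposite edges of a plaquette, write $e^{\lambda n_en_{e'}}=1+u\,n_en_{e'}$ and expand. The factors $u$ glue dimers into *stacks*. A stack of size $k$ consists of $k$ consecutive rungs joined by $k-1$ links, and has weight $u^{k-1}$. A stack of size one is called a *single*. Let $Y(S)$ be the total weight of the tilings of $\Lambda\setminus S$ by stacks.

The only terms of $Z(S)$ missing from $Y(S)$ are those using all $L$ links of some ladder. For $0\le u\le\frac14$, omitting them multiplies the weight of each covering by a factor between $(1-5^{-L})^{2L}$ and $1$. The tiling model therefore has the same limits as (1), and $Y(\{x,y\})/Y(\emptyset)\le2M_L(x,y)$.

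Call a polynomial *stable* if it does not vanish when all its variables have positive real part. By Hurwitz's theorem, fixing a variable on the imaginary axis leaves a polynomial that is stable or identically zero.

**Lemma 1.** *For $|u|\le\frac14$, the polynomial $P(\zeta)=\sum_SY(S)\prod_{x\notin S}\zeta_x$ is stable.*

*Proof.* Choose $\sigma=\pm1$ with $\sigma|u|=-u$. On each ladder define a Hermitian hopping matrix $K$, equal to $\sigma^j/\sqrt2$ on rung $j$ and to $\sqrt{|u|}$ on the legs. On the two legs of one chosen plaquette, multiply $K$ by $i$ in the forward direction and by $-i$ in the backward direction.

The polynomial $\det(1+i\,\mathrm{diag}(\zeta)K)$ is stable, because $\mathrm{diag}(1/\zeta)+iK$ has positive definite Hermitian part. Its expansion runs over disjoint edges and cycles, with a factor $\zeta_x$ for each covered site. A rung has weight $\frac12$ and a leg has weight $|u|$. A cycle of length $2k\ge4$ has weight $(-1)^{k-1}\,2\,\mathrm{Re}\prod K$.

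The number of legs that a cycle uses has the same parity in every plaquette of the ladder. If it is odd, the cycle uses exactly one imaginary leg, and its weight is zero. If it is even, the cycle is the boundary of a stack of size $k$. Then $\prod K=\frac12(-u)^{k-1}$, and its weight is exactly $u^{k-1}$.

Now consider the stable polynomial

$$\prod_{\rm ladders}\det\big(1+i\,\mathrm{diag}(\zeta)K\big)\prod_{{\rm edges}\ xy}\Big[1+\big(\tfrac12-2|u|\big)\zeta_x\zeta_y\Big]. \tag{2}$$

Discard all monomials of degree two or more in some variable. This enforces the hard core. Each edge receives the total weight $\frac12+2|u|+(\frac12-2|u|)=1$, so what remains is $P$.

It is known that this truncation preserves stability [12], and we recall why. Fix all variables but one in the right half-plane. The polynomial is then $a_0\prod_j(1+\rho_j\zeta)$ with $\mathrm{Re}\,\rho_j\ge0$. Here $a_0\neq0$ by Hurwitz's theorem, since the full constant term is $1$. The truncation $a_0(1+\zeta\sum_j\rho_j)$ has no zero with $\mathrm{Re}\,\zeta>0$. Repeat for each variable. ∎

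*From monomers to dimers* — In this section $0\le u\le\frac14$, so tilings carry a probability measure. Adding a single shows that

$$Y(S\cup e)\le Y(S) \tag{3}$$

for any edge $e$ outside $S$.

**Lemma 2.** *Let $Y=Y(S)>0$. Let $bw$ and $b'w'$ be disjoint edges outside $S$, with $b,b'$ even. Let subscripts denote sites added to $S$. Then*

$$|Y\,Y_{bwb'w'}-Y_{bw}Y_{b'w'}|\le Y\,(Y_{bw'}+Y_{b'w}). \tag{4}$$

This is a form of the Rayleigh inequality for stable polynomials [13]. A related bound for Gutzwiller-projected fermions appears in [14].

*Proof.* In $P$, set $\zeta=0$ on $S$. Pass to the variables $z_x=1/\zeta_x$ elsewhere, clear denominators, and set $z=0$ except at the four sites. Only monomials with equally many even and odd sites survive. Next put $z_{b'}=is$ and $z_{w'}=i$, with $s$ real. The result,

$$(Y-sY_{b'w'})+iY_{bw'}z_b+isY_{b'w}z_w+(Y_{bw}-sY_{bwb'w'})z_bz_w,$$

is stable or zero.

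For real $p,q,q',r$, a zero of $p+iqz+iq'z'+rzz'$ satisfies $\mathrm{Re}\,z'=-(pr+qq')\,\mathrm{Re}\,z/|iq'+rz|^2$. Stability thus requires $pr+qq'\ge0$. Hence, for all real $s$,

$$(Y-sY_{b'w'})(Y_{bw}-sY_{bwb'w'})+sY_{bw'}Y_{b'w}\ge0 .$$

Put $P_1=YY_{bwb'w'}$, $P_2=Y_{bw}Y_{b'w'}$ and $P_3=Y_{bw'}Y_{b'w}$. The discriminant condition is $(P_1+P_2-P_3)^2\le4P_1P_2$, which gives $|\sqrt{P_1}-\sqrt{P_2}|\le\sqrt{P_3}$. By (3), $\sqrt{P_1}+\sqrt{P_2}\le2Y$. Multiplying the two bounds and using $2\sqrt{P_3}\le Y_{bw'}+Y_{b'w}$ proves (4). ∎

Because (4) holds for every $S$, it survives conditioning on stacks. This lets us treat extended observables at a cost that is only polynomial in their size. Let $M_L^*(r)$ be the maximum of $M_L(x,y)$ over pairs at distance at least $r$.

**Lemma 3.** *In the tiling measure on $\Lambda$, for $F,F'$ as in Theorem 1(a),*

$$|\mathrm{Cov}(F,F')|\le C|A||B|\,\big[M_L^*(d/2)+e^{-d/4}\big]. \tag{5}$$

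*Proof.* Enumerate $A=\{x_i\}$ and $B=\{y_j\}$. Let $\tau_i$ and $\tau'_j$ be the stacks covering $x_i$ and $y_j$. They determine $F$ and $F'$.

For random variables $\mathcal X,\mathcal X',\mathcal W$, let $\beta(\mathcal X;\mathcal X'|\mathcal W)$ be the mean total variation distance between the joint law of $\mathcal X,\mathcal X'$ given $\mathcal W$ and the product of its marginals. It is also the mean distance between the laws of $\mathcal X'$ given $(\mathcal X,\mathcal W)$ and given $\mathcal W$. The triangle inequality, applied in each argument in turn, gives

$$|\mathrm{Cov}(F,F')|\le2\sum_{i,j}\beta(\tau_i;\tau_j'\,|\,\tau_{<i},\tau'_{<j}). \tag{6}$$

Fix $i,j$ and an outcome of the earlier stacks. If these have weight $W$ and cover $S$, the outcome has probability $WY(S)/Y(\emptyset)$. The rest of the system is the tiling model on $\Lambda\setminus S$. The conditional distance vanishes if $x_i$ or $y_j$ lies in $S$. Otherwise it equals

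$$\tfrac12\sum_{\tau\ni x_i,\ \tau'\ni y_j}|\mathrm{Cov}_S(1_\tau,1_{\tau'})|,$$

where $\tau,\tau'$ run over stacks outside $S$.

At most $4k$ stacks of size $k$ contain a given site, and by (3) each has probability at most $u^{k-1}$. Pairs in which either size exceeds $d/4$ therefore contribute at most $Ce^{-d/4}$.

In the remaining pairs, $\tau$ and $\tau'$ are at distance at least $d/2$. Let $k,k'$ be their sizes. Let $I_a$ indicate that rung $a$ of $\tau$ is a single, and define $I'_{a'}$ likewise. Then

$$\mathrm{Cov}_S(1_\tau,1_{\tau'})=u^{k+k'-2}\,\mathrm{Cov}_S\Big(\prod_aI_a,\prod_{a'}I'_{a'}\Big).$$

Any indicators $I,J,J'$ with $\mathbb P(I=1)>0$ satisfy

$$\mathrm{Cov}(IJ,J')=\mathbb P(I=1)\,\mathrm{Cov}(J,J'|I=1)+\mathbb E(J|I=1)\,\mathrm{Cov}(I,J').$$

Iterating in both arguments bounds the absolute covariance of the two products by

$$\sum_{a,a'}\mathbb P_S(E_{aa'})\,|\mathrm{Cov}_S(I_a,I'_{a'}|E_{aa'})|,$$

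where $E_{aa'}$ is the event that all earlier rungs of both stacks are singles.

This event replaces $S$ by a larger set $S'$, and it has probability $Y(S')/Y(S)$. Apply (4) to $S'$, and then use (3) to put the earlier rungs back. If rungs $a,a'$ are $bw,b'w'$, their term is at most

$$\big[Y(S\cup\{b,w'\})+Y(S\cup\{b',w\})\big]/Y(S).$$

We now average over the outcomes that avoid $\tau$ and $\tau'$. The factor $Y(S)$ cancels. A tiling of $\Lambda\setminus\{b,w'\}$ extends at most one outcome, so

$$\sum_{\rm outcomes}W\,Y(S\cup\{b,w'\})\le Y(\{b,w'\})\le2M_L^*(d/2)\,Y(\emptyset).$$

The same holds for $\{b',w\}$. The remaining sum over $\tau,\tau',a,a'$ is at most $(\sum_k4k^2u^{k-1})^2<\infty$. Inserting these bounds in (6) proves (5). ∎

*Height representation* — The estimates (7)–(14) hold for every $\lambda>0$. Put $\varepsilon_x=(-1)^{x_1+x_2}$, and on each plaquette $f$ define

$$\xi_1(f)=\varepsilon_f(n_{\rm right}-n_{\rm left}),\qquad \xi_2(f)=-\varepsilon_f(n_{\rm top}-n_{\rm bottom}).$$

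Let $D_i\psi(f)=\psi(f+e_i)-\psi(f-e_i)$. Without monomers, $\xi_i=D_ih$. With monomers on $S$, the alternating sum of the hard-core constraints at the corners of $f$ gives

$$(D_1\xi_2-D_2\xi_1)(f)=-\sum_{x\in S,\ x\in f}\varepsilon_x. \tag{7}$$

Each edge belongs to two pairs of opposite edges, and $2nn'=n+n'-(n-n')^2$. Hence

$$N(\omega)=\tfrac12(L^2-|S|)-\tfrac12\|\xi\|^2. \tag{8}$$

The interaction is thus exactly a squared height gradient, and the method of Gaussian domination [15] applies. Reflection positivity was used for this interaction in [6]. For a real field $a=(a_i(f))$, let

$$Q(S,a)=\sum_\omega e^{-\lambda\|\xi-a\|^2/2},$$

summed over coverings of $\Lambda\setminus S$.

**Lemma 4.** *$Q(S,a)\le Q(\emptyset,0)$ for all $S$ and $a$.*

*Proof.* Cut the torus in half along two parallel lines that bisect edges, and fix the dimers crossing them. Pairs of crossing edges then contribute a fixed positive factor. The halves interact only through *straddling* pairs, whose two edges lie in opposite halves and are mirror images. Each such pair contributes a Gaussian in $n-n'\mp a$, which is the Fourier transform of a positive measure. The Cauchy–Schwarz inequality gives

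$$Q(S,a)^2\le Q(S^+,a^+)\,Q(S^-,a^-). \tag{9}$$

Here $(S^\pm,a^\pm)$ is obtained by keeping one half together with the crossing pairs, reflecting it onto the other half, and setting $a=0$ on straddling pairs.

Since $Q\to0$ as $\|a\|\to\infty$, it has a maximum. Call a *defect* a nonzero component of $a$, or an edge with exactly one endpoint in $S$. Choose a maximizer with the fewest defects. By (9), both reflected configurations are maximizers. If some defect were a straddling pair or a crossing edge, they would have fewer defects on average. Every defect is of this kind for some cut, so there are none.

Thus $a=0$, and $S$ is $\emptyset$ or $\Lambda$. Finally $Q(\Lambda,0)=1\le Q(\emptyset,0)$, because a columnar covering has $\xi=0$. ∎

Taking $a=J/\lambda$ and using (8), we obtain for every $S$ and every real source $J$

$$\sum_{\omega\ {\rm covering}\ \Lambda\setminus S} e^{\lambda N(\omega)+(J,\xi)}\le Z(\emptyset)\,e^{T\|J\|^2/2}. \tag{10}$$

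For $S=\emptyset$ we have $\langle\xi\rangle=0$, and the second order in $J$ gives

$$\langle(J,\xi)^2\rangle\le T\|J\|^2. \tag{11}$$

The plaquettes split into four square sublattices of spacing two, on each of which $D$ is the nearest-neighbor gradient. Recall that the effective resistance between points of $\mathbb Z^2$ at distance $r$ is $\pi^{-1}\ln r+O(1)$, and that it is the limit of the torus resistances. Choosing for $J$ a unit current flow in (11) gives $V(n)\le C\ln n$ for even $n$. Odd $n$ follows because height increments are bounded.

For $S=\{0,(n,0)\}$ with $n$ odd, choose $J=(D_2\psi,-D_1\psi)$. By (7), $(J,\xi)$ does not depend on $\omega$, and (10) becomes

$$M_L(n)\le\exp\Big[\sum_{f\ni0}\psi(f)-\sum_{f\ni(n,0)}\psi(f)+\tfrac T2\|D\psi\|^2\Big].$$

We optimize over $\psi$, in the spirit of McBryan and Spencer [16]. Each monomer touches one plaquette of each sublattice. On a given sublattice the minimum of the exponent is $-\mathcal R/(2T)$, where $\mathcal R$ is the resistance across $(n\pm1)/2$ spacings. Adding the four contributions yields

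$$M(n)\le Cn^{-2/(\pi T)}. \tag{12}$$

We also need a standard monotonicity consequence of reflection positivity (compare [17]). Let $n,n'<L$ be odd. For sites $x,y$ with horizontal separation $(n+n')/2$, Eq. (9) with $a=0$ gives $M_L(x,y)^2\le M_L(n)M_L(n')$. So $M_L(n)$ is convex on odd integers. It is also symmetric under $n\to L-n$, and hence nonincreasing up to $L/2$. Choosing $|n-n'|\le2$ and using rotation symmetry, we get

$$M_L^*(r)\le M_L(n)\qquad(n<r,\ n\text{ odd}). \tag{13}$$

The same reflection, with a factor $n_e-\frac14$ inserted in each half, gives $G(n)\ge0$ and $G(\frac{n+n'}2)^2\le G(n)G(n')$ for odd $n,n'$. A bounded convex sequence is nonincreasing, so

$$|G(r)|\le G(n)\qquad(n\le r,\ n\text{ odd}). \tag{14}$$

Now let $T\ge T_0$. Combining (5) and (13) and letting $L\to\infty$, we find for odd $n<d/2$

$$|\langle FF'\rangle-\langle F\rangle\langle F'\rangle|\le C|A||B|\,\big[M(n)+e^{-n/2}\big]. \tag{15}$$

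Together with (12), this proves part (a) and the upper bound on $G$.

*Lower bounds and roughness* — We use a twist argument of Lieb–Schultz–Mattis type [18,19]. Define

$$H_m(f)=\frac1m\sum_{j=0}^{m-1}h(f+2je_1),\qquad U(f)=e^{2\pi i[H_m(f)-h(f)]}.$$

The variable $U(f)$ depends on the dimers touching $2m$ consecutive sites of one row.

The height rule gives $h(1,1)-h(0,0)\in\frac12+\mathbb Z$. Hence

$$U(1,1)=-U(0,0)\,e^{2\pi i\delta},\qquad \delta=H_m(1,1)-H_m(0,0).$$

The variable $\delta$ is an average of $m$ translates of a local variable of mean zero, so part (a) implies $\langle\delta^2\rangle\to0$ as $m\to\infty$. Translation by $(1,1)$ preserves both the measure and the height rule, so $\langle U(1,1)\rangle=\langle U(0,0)\rangle$. Therefore

$$|\langle U(0,0)\rangle|\le\pi\langle\delta^2\rangle^{1/2}\to0 .$$

For $f\in2\mathbb Z^2$, the difference $h(f)-h(0,0)$ is an integer. Thus $U(f)\overline{U(0,0)}=e^{2\pi iX}$, where $X=H_m(f)-H_m(0,0)$. If $n$ is odd and the two segments are more than $2n$ apart, Eq. (15) and $\cos t\ge1-t^2/2$ give

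$$1-2\pi^2\langle X^2\rangle\le o(1)+Cm^2\big[M(n)+e^{-n/2}\big]\qquad(m\to\infty). \tag{16}$$

We apply this in two geometries.

First take $f=(0,2n+2)$. Then $X=(J,\xi)$, where $J$ has $m(n+1)$ nonzero components, all equal to $1/m$. By (11), $\langle X^2\rangle\le T(n+1)/m$. For $m=\lceil4\pi^2T(n+1)\rceil$, the left side of (16) is at least $\frac12$. This proves $M(n)\ge cn^{-2}$ for large odd $n$, and monotonicity extends it to all odd $n$.

Next take $f=(2R,0)$ with $R=m^{\lceil4T\rceil}$, and $n$ of order $R$. By (12), the last term of (16) is $O(m^{2-8/\pi})$, which tends to zero. Hence

$$\langle X^2\rangle\ge1/(4\pi^2)\qquad\text{for all large }m. \tag{17}$$

The increments $j_x=h(x+1,0)-h(x,0)$ have covariance $\Gamma(r)=(-1)^rG(r)$. Write $\Gamma(r)=\int e^{ikr}\,d\mu(k)$. The positive measure $\mu$ has no atoms, since $\Gamma(r)\to0$. With $d\nu=|1-e^{ik}|^{-2}d\mu$,

$$V(\ell)=\int|1-e^{ik\ell}|^2d\nu,\qquad\langle X^2\rangle\le4\int\Big|\frac1m\sum_{j=0}^{m-1}e^{2ijk}\Big|^2d\nu .$$

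If $\nu$ were finite, dominated convergence would contradict (17). So $\nu$ has infinite mass.

Let $0\le\chi\le1$ be a smooth function on the circle that vanishes near $k=0$. The integral $\int\chi e^{ik\ell}d\nu$ is the convolution of $\Gamma$ with a summable sequence, so it tends to zero as $\ell\to\infty$. Thus $\liminf V(\ell)\ge2\int\chi\,d\nu$, and the right side can be made arbitrarily large. This proves (c).

We also have

$$V(\ell)=\sum_{|r|<\ell}(\ell-|r|)\Gamma(r). \tag{18}$$

If $\sum r|G(r)|$ were finite, (18) would equal $\ell\sum_r\Gamma(r)+O(1)$. It would then be bounded or grow linearly, and (c) excludes both.

It remains to bound $G$ pointwise. In the second geometry $X=\sum_x\phi_xj_x$, where

$$0\le\phi_x\le1,\qquad \sum_x\phi_x=2R,\qquad \sum_x(\phi_{x+r}-\phi_x)^2\le2r^2/m .$$

Now let $n$ be any odd integer and put $s_n=\sum_{|r|\le n}\Gamma(r)$. Splitting the sums at distance $n$ and using (14), we get for $\ell>n$

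$$\langle X^2\rangle\le s_n\sum_x\phi_x^2+\frac{Cn^3}m+4R^2G(n),\qquad V(\ell)\ge\ell s_n-2n^2-\ell^2G(n).$$

Choose $m=n^4$ and $\ell=R^2$. Since $V(\ell)\le C\ln\ell$, the second inequality gives $s_n\le o(1/R)+R^2G(n)$. The first, with (17), then gives $1/(4\pi^2)\le o(1)+CR^3G(n)$. As $R^3=n^\kappa$, we obtain $G(n)\ge cn^{-\kappa}$ for large odd $n$, and by (14) for all odd $n$. Theorem 1 is proved. ∎

*Doping with monomers* — For a finite set $\Omega\subset\mathbb Z^2$, let $\Xi_\Omega(z)$ be the partition function with weight $e^{\lambda N}$ and a factor $z$ per monomer.

**Theorem 2.** *(a) Let $|u|\le\frac14$. This means $T\ge T_0$ for $v=-1$, and $T\ge1/\ln(4/3)\approx3.48$ for $v=+1$. Then all zeros of $\Xi_\Omega$ lie on the imaginary axis, and the bulk free energy is analytic for all $z>0$.*

*(b) For $v=-1$, $T\ge T_0$ and any $z>0$, the connected dimer–dimer and monomer–monomer correlations decay exponentially, uniformly in $\Omega$.*

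*Proof.* Embed $\Omega$ in a torus so large that $\Omega$ contains no complete ladder. The stack expansion is then exact. By Lemma 1, $\Xi_\Omega$ is stable as a function of site-dependent fugacities $z_x=1/\zeta_x$. Since $\Xi_\Omega(-z)=\pm\Xi_\Omega(z)$, its zeros at uniform fugacity are imaginary.

As a function of one $z_x$, $\Xi_\Omega$ is affine with slope $\Xi_{\Omega\setminus x}\ne0$, and its root has nonpositive real part. Hence $|\Xi_\Omega/\Xi_{\Omega\setminus x}|\ge\mathrm{Re}\,z$. The ratios $\rho_S=\Xi_{\Omega\setminus S}/\Xi_\Omega$ therefore obey

$$|\rho_S(z)|\le(\mathrm{Re}\,z)^{-|S|}\qquad(\mathrm{Re}\,z>0). \tag{19}$$

Taking $S=\Omega$, and using $|\Xi_\Omega(z)|\le\Xi_\Omega(|z|)$, shows that the functions $|\Omega|^{-1}\ln\Xi_\Omega$ form a normal family in the right half-plane. Along growing boxes they converge for real $z>0$, by the usual subadditivity argument. Vitali's theorem then proves (a).

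For (b) we follow the strategy of Penrose and Lebowitz [20], and let constants depend on $z$. Put $\Delta=\rho_{S\cup S'}-\rho_S\rho_{S'}$ for sets $S,S'$ at distance $d$. For large $|z|$, the stacks form a dilute polymer gas with activities $u^{k-1}z^{-2k}$. The convergent cluster expansion [21] gives $|\Delta|\le C^{|S|+|S'|}e^{-d}$ there.

Apply Hadamard's three-circles theorem in the right half-plane. Take the inner disc in the region of large $|z|$, and use (19) on an outer disc containing the given $z$. This yields

$$|\Delta(z)|\le C^{|S|+|S'|}e^{-cd}. \tag{20}$$

For two sites, $z^2\Delta$ is the monomer covariance, which settles that case.

For dimers, $n_e$ is the sum of $1_\tau$ over the stacks that have $e$ as a rung. Disjoint stacks satisfy $\mathrm{Cov}(1_\tau,1_{\tau'})=u^{k+k'-2}\Delta$. A stack of size $k$ still has probability at most $u^{k-1}$, so for any $\eta>0$ the sizes above $\eta d$ contribute an amount exponentially small in $d$. For small enough $\eta$, (20) shows that the other terms do too. ∎

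*Discussion and conclusion* — We have shown that the critical phase found numerically in [7] contains the whole range $T\ge1/\ln(5/4)$, and that in this range any amount of doping destroys it. Together with the low temperature order of [5,6], this places a transition at a positive temperature no larger than $T_0$.

Suppose the monomer and dimer exponents $\alpha_m$ and $\alpha_d$ of [7] exist. Then (12) gives $\alpha_m\ge2/(\pi T)$ at every temperature. For $T\ge T_0$, Theorem 1 and (15) give $\alpha_m\le\min(2,\alpha_d)$.

We have not proved the Kosterlitz–Thouless nature of the transition, the relation $\alpha_m\alpha_d=1$, or a logarithmic lower bound on $V$ throughout $T\ge T_0$. The value of $T_0$ comes from the requirement $\frac12-2|u|\ge0$ in (2), and need not be optimal. Stability in all domains cannot extend to $T_c$, however. A single plaquette has $\Xi=z^4+4z^2+2(1+u)$, whose zeros leave the imaginary axis when $u>1$, that is, when $T<1/\ln2$. In Coulomb gas language, $\alpha_m\le\alpha_d$ means a coupling $g\le1$, whereas the transition is expected at $g=4$. Reaching it will require a different argument.
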